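\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mass}{mass}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{The critical exponent for well-posedness in $BV^s$ of $2\times2$ systems with a linearly degenerate field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent ABSTRACT. -- This article deals with strictly hyperbolic systems of two conservation laws having one linearly degenerate field. Neither convexity nor a triangular structure is assumed. For $s>1/2$, we prove that small data in $BV^s$ generate a global entropy solution, which is unique and depends continuously on the data. The exponent cannot be lowered. For an analytic system with a strictly convex entropy, we construct small data, lying in $BV^s$ for every $s<1/2$, with two entropy solutions, each having a single shock. The critical regularity for well-posedness is therefore $s=1/2$, and not the exponent $1/3$ of the existence theory.

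\tableofcontents

\section{Introduction}

The subject of this paper is the Cauchy problem, for $t>0$ and $x\in\R$,
\begin{equation}\label{sys}
\partial_tu+\partial_xF(u)=0,\qquad u(0,x)=u_0(x)\in\R^2,
\end{equation}
where the flux $F$ is smooth, strictly hyperbolic, and has one linearly degenerate field. Nothing is assumed on the other field. The simplest examples are the triangular systems
\begin{equation}\label{tri}
\partial_tu_1+\partial_xf(u_1)=0,\qquad \partial_tu_2+\partial_x\big(a(u_1)u_2\big)=0 .
\end{equation}
Other examples come from chromatography, elasticity and traffic flow \cite{HJ}.

For data of small total variation, \eqref{sys} is well posed \cite{BC,AM,BB2}. Much less is known when the variation is infinite. Bourdarias, Choudhury, Guelmame and Junca \cite{BCGJ} proved that \eqref{tri}, with a possibly nonconvex $f$, has bounded entropy solutions when $u_1$ is initially in $BV^{1/3}$. They gave an example of blow-up below this exponent and left uniqueness open. Haspot and Junca \cite{HJ} obtained existence at the same exponent, for small data, when one field is linearly degenerate and the other genuinely nonlinear. Since $BV^s$ functions have traces, they asked whether the uniqueness theory extends to these spaces. Glass \cite{Gl} proved existence for $s\ge2/3$ for $2\times2$ systems with $r_i\cdot\nabla\lambda_i\ge0$. The available well-posedness theorems for data of infinite variation rely on some special structure. They concern Temple systems \cite{BG,Bi}, triangular systems with a convex flux \cite{BS}, or systems with two genuinely nonlinear fields, for which the variation becomes locally finite at once \cite{BMV,CFK}.

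Here we find the critical exponent for the whole class \eqref{sys}: the problem is well posed for $s>1/2$, and uniqueness fails in general for $s<1/2$. The reason for the new exponent is the following. When a shock meets two rough waves $w$ and $z$, one from each family, the sensitivity of its position involves an integral $\int w\,dz$. By Young's theorem \cite{Y}, such an integral is controlled for $s>1/2$. Below that value the two waves can resonate and drive two shock curves apart.

The proof of well-posedness compares two wave front tracking solutions by shifting the fronts, as Bressan and Colombo did in \cite{BC}. We estimate the variation of the \emph{primitive} of $u$, in a fractional norm. Two facts make this possible. First, after each shock has been filled in by a suitable curve, this variation and the pair $(u,F(u))$ solve the same linear system, and every interaction reduces to a few elementary steps. Second, this system satisfies a two-parameter form of Young's inequality. The one-parameter inequality was already used by Glass \cite{Gl} in his existence proof.

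The rest of this section fixes the setting, and Section \ref{s:main} states the two theorems. Section \ref{s:riem} treats the Riemann problem. Section \ref{s:wft} reduces the stability of wave front tracking to an estimate on certain graphs, which is proved in Section \ref{s:est}. Well-posedness follows in Section \ref{s:wp}, and the counterexample is built in Section \ref{s:non}. Two auxiliary lemmas are proved in the appendices.

\subsection{The hyperbolic system}

Let $\lambda_1<\lambda_2$ be the eigenvalues of $DF$, with eigenvectors $r_1,r_2$. Changing $x$ into $-x$ if necessary, we assume $r_2\cdot\nabla\lambda_2=0$. All solutions stay near a constant state. After affine changes of variables, this state is $0$, $F(0)=0$ and $DF(0)=\mathrm{diag}(-1,0)$.

Let $\sw$ be a Riemann invariant with $r_2\cdot\nabla\sw=0$, $\sw(0)=0$ and $\nabla\sw(0)=(1,0)$. Both $\lambda_2$ and $F-\lambda_2u$ are constant along $r_2$. Hence
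\begin{equation}\label{normal}
F(u)=a(\sw(u))\,u+G(\sw(u)),\qquad a(0)=0,\quad G(0)=0,\quad G'(0)=(-1,0),
\end{equation}
and $\lambda_2=a(\sw)$.

\subsection{Weak and entropy solutions}

A \emph{weak solution} is a bounded function $u\in C([0,\infty);L^1_{loc})$ which solves \eqref{sys} in the sense of distributions. It has a Lipschitz \emph{potential} $U$, unique up to a constant, with
\[
\partial_xU=u,\qquad \partial_tU=-F(u).
\]
A small jump $(u_-,u_+)$ satisfying the Rankine--Hugoniot condition is a \emph{contact} if $\sw(u_-)=\sw(u_+)$, and a \emph{1-shock} otherwise. Contacts are \emph{admissible}. A 1-shock with speed $c(u_-,u_+)$ is admissible if it satisfies Liu's condition \cite{Liu}:
\[
c(u_-,u_+)\le c(u_-,\tilde u)
\]
for all $\tilde u$ between $u_-$ and $u_+$ on the first Hugoniot curve of $u_-$. For \eqref{tri}, this is Oleinik's condition on $u_1$.

\begin{definition}[entropy solution]
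A weak solution is an entropy solution if, for almost every $t$, the function $u(t,\cdot)$ has one-sided limits everywhere and all its jumps are admissible.
\end{definition}

\subsection{$BV^s$ functions}

For $0<s\le1$, and for a function on $\R$ or a finite sequence, set
\[
TV^sf=\sup_{x_0<\dots<x_n}\sum_i|f(x_i)-f(x_{i-1})|^{1/s},\qquad \|f\|_{BV^s}=\sup|f|+(TV^sf)^s .
\]
We write $TV=TV^1$ and $BV^{s-0}=\bigcap_{s'<s}BV^{s'}$. Functions defined almost everywhere are taken right-continuous. Our estimates use, for $0<s<1$, the norm
\[
\|f\|_s=\inf\Big\{\sum_{j\ge0}2^{js}\big(\sup|f_j|+2^{-j}\,TVf_j\big)\ :\ f=\sum_{j\ge0}f_j\Big\}.
\]
It defines a real interpolation space $B^s$ between $L^\infty$ and $BV$ (compare \cite{BP}), and
\[
BV^{s'}\subset B^s\subset BV^s\qquad\text{for } s<s'.
\]
The following properties are proved in Appendix \ref{a:B}.

\begin{lemma}\label{l:B}
\begin{enumerate}
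\item[(a)] We have $\frac13\|f\|_{BV^s}\le\|f\|_s\le\sup|f|+TVf$. For $s<s'$,
\[
\|f\|_s\le C(\sup|f|)^{1-s/s'}\|f\|_{BV^{s'}}^{s/s'} .
\]
\item[(b)] The norm $\|\cdot\|_s$ does not increase under a monotone change of variable. It is lower semicontinuous for pointwise convergence, and bounded sequences have pointwise convergent subsequences.
\item[(c)] If $\Psi$ is Lipschitz and $\Psi(0)=0$, then $\|\Psi(f)\|_s\le C\Lip(\Psi)\|f\|_s$.
\item[(d)] Suppose that terms are inserted in a finite sequence $(f_i)$, so that the variation from $f_i$ to $f_{i+1}$ becomes at most $C_0|f_{i+1}-f_i|$. Then the norm grows by a factor depending only on $C_0$.
\item[(e)] If $f$ is Lipschitz, then $\int_\R|f'|^{1+1/s}\,dx\le C\sup|f|\;\|f'\|_{BV^s}^{1/s}$.
\end{enumerate}
\end{lemma}

\section{Main results}\label{s:main}

\begin{theorem}[Well-posedness for $s>1/2$]\label{t:main}
Let $F$ be smooth and strictly hyperbolic near $0\in\R^2$, with one linearly degenerate field, and let $1/2\le s<1$. There are constants $C,\eps>0$ and a map $u_0\mapsto u(t)=S_tu_0$, defined for $\|u_0\|_s\le\eps$ and all $t\ge0$, with the following properties.
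\begin{enumerate}
\item The function $u$ is an entropy solution of \eqref{sys}, and $\|u(t)\|_s\le C\|u_0\|_s$.
\item The potentials of two such solutions satisfy
\begin{equation}\label{lip}
\|\bar U(t)-U(t)\|_s\le C\,\|\bar U(0)-U(0)\|_s .
\end{equation}
In particular,
\begin{equation}\label{holder}
\int_\R|\bar u(t,x)-u(t,x)|^{1+1/s}\,dx\le C\,\|\bar u_0-u_0\|_{L^1}.
\end{equation}
\item If $s>1/2$, every entropy solution with data $u_0$ and $\sup_t\|u(t)\|_s\le C\eps$ equals $S_tu_0$.
\end{enumerate}
\end{theorem}

By Lemma \ref{l:B}(a), all three statements apply to small data in $BV^{s'}$ for any $s'>1/2$, with any fixed $s\in(1/2,s')$. The $BV^{s'}$ norm may even be large if the amplitude is correspondingly small. The uniqueness statement requires no entropy function, no tame oscillation condition and no bound along space-like curves.

To see that the exponent is optimal, consider the system
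\begin{equation}\label{ex}
\begin{aligned}
\partial_t\Big(w+\frac{z^2}2\Big)+\partial_x\Big(-w+\frac{w^6}6\Big)&=0,\\
\partial_t\Big(z+\frac{w^2}2\Big)+\partial_x\Big(-\frac{w^2}2+\frac{w^7}7\Big)&=0 .
\end{aligned}
\end{equation}
Near $0$, its flux is an analytic function of $u=(w+z^2/2,\,z+w^2/2)$. Its eigenvalues are $\lambda_1=-1+w^5$ and $\lambda_2=0$, and $\eta=w^2+z^2$ is a strictly convex entropy.

\begin{theorem}[Non-uniqueness for $u_0\in BV^{1/2-0}$]\label{t:non}
For every $s<1/2$ and $\eps>0$, there is $u_0\in BV^{1/2-0}$, smooth outside $x=0$, for which \eqref{ex} has two distinct global entropy solutions $u^\pm$ such that:
\begin{itemize}
\item $\sup_t\|u^\pm(t)\|_{BV^s}\le\eps$;
\item $u^\pm$ is continuous outside one $C^1$ shock curve and satisfies the entropy inequality for $\eta$;
\item $u^\pm$ is the $L^1_{loc}$ limit of entropy solutions which are Lipschitz on each side of one shock and have data in $BV$.
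\end{itemize}
\end{theorem}

In particular, uniqueness fails for small data in $BV^{1/3}$. By the last property, the solution operator has no continuous extension to $u_0$. No admissibility criterion that accepts classical shocks and is stable under limits can therefore restore uniqueness. The mechanism differs from that of the examples obtained by convex integration \cite{CVY,Kr}, which either are not known to satisfy an entropy condition or have no strong traces.

These theorems do not decide uniqueness in $BV^{1/2}$ itself, and Theorem \ref{t:main} does not cover systems with two nonlinear fields. Particular systems, such as \eqref{tri}, may also be well posed below $1/2$. On the other hand, \eqref{ex} satisfies $r_i\cdot\nabla\lambda_i\ge0$, so Theorem \ref{t:non} also limits any uniqueness theory for the class of \cite{Gl}.

\section{The Riemann problem}\label{s:riem}

For each integer $\nu$, choose polynomials $a_\nu,G_\nu,\sw_\nu$ with the same values and first derivatives at $0$ as $a,G,\sw$. We require that they converge to these functions, with all derivatives, on a fixed neighbourhood of $0$. They define a flux $F_\nu$ by \eqref{normal}. This section applies to both $F$ and $F_\nu$, with constants and neighbourhoods independent of $\nu$ for large $\nu$. We omit the index.

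\subsection{Edges and links}

An \emph{extended state} is a pair $(w,\rho)\in\R\times\R^2$ near $0$. We attach to it
\[
V=a(w)\rho+G(w),\qquad v=\sw(\rho)-w,\qquad b=a'(w)\rho+G'(w).
\]
It is a \emph{true state} if $v=0$, and it is then identified with $u=\rho$. For a true state, $V=F(\rho)$ and $DF=aI+b\otimes\nabla\sw$. Thus $b$ is a 1-eigenvector and $\lambda_1=a+\nabla\sw\cdot b$.

We write $P=(X,Y)$, with $X=(\rho_1,V_1)$ and $Y=(\rho_2,V_2)$. Since $\partial_wV_1=-1$ at $0$, the point $P$ determines $(w,\rho)$. So
\[
\kappa_1=\frac{b_2}{b_1},\qquad \kappa_2=-\frac{\partial_2\sw(\rho)}{\partial_1\sw(\rho)}
\]
are smooth functions of $(\rho,V_1)$ vanishing at $0$. We extend them to smooth functions of $P\in\R^4$ with compact support.

An \emph{edge} is a curve of extended states, parametrized by $[0,1]$, on which $X$ is affine and $d\rho$ is parallel to $b$. A \emph{link} is such a curve on which $w$ and $v$ are constant and $\rho_2$ is affine. From $dV=a\,d\rho+b\,dw$ we get
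\begin{equation}\label{EL}
\begin{aligned}
&\text{on an edge:}&& X\text{ is affine and } dY=\kappa_1(P)\,dX,\\
&\text{on a link:}&& Y\text{ is affine and } dX=\kappa_2(P)\,dY .
\end{aligned}
\end{equation}
Brackets denote increments. Between two extended states $(w,\rho)$ and $(\tilde w,\tilde\rho)$,
\begin{equation}\label{bbar}
[V]=a(\tilde w)[\rho]+[w]\,\bar b,\qquad \bar b=\frac{[a]\rho+[G]}{[w]},
\end{equation}
and $\bar b$ is a smooth function of $(w,\tilde w,\rho)$. An edge has \emph{speed} $c$ if $[X]$ is a nonzero multiple of $(1,c)$. Then $dV=c\,d\rho$. For $c$ near $-1$, the edge therefore lies on the curve
\begin{equation}\label{curve}
\tilde\rho=\rho+\frac{(\tilde w-w)\,\bar b}{c-a(\tilde w)} .
\end{equation}

\begin{lemma}\label{l:edge}
\begin{enumerate}
\item[(a)] Given an extended state and a small pair $(\tilde w,\tilde v)$, there is a unique small edge starting from this state and ending with $(w,v)=(\tilde w,\tilde v)$. Its end is determined by
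\[
[\rho]\wedge\bar b=0,\qquad \sw(\tilde\rho)=\tilde w+\tilde v .
\]
Two extended states with the same $(w,v)$ are joined by a unique link.
\item[(b)] If $(w,\rho)$ is a true state, the quotient $\tilde v/(\tilde w-w)$ on the curve \eqref{curve} increases strictly with $c$. The 1-shocks are the pairs of distinct true states joined by an edge. Such a shock is admissible if and only if $[w]\,v\le0$ along the edge.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) An edge is determined by its origin and by $[X]$. At $0$ we have $dw=-dV_1$ and $dv=d\rho_1+dV_1$, so the inverse function theorem applies. By \eqref{EL}, $[V]\wedge[\rho]=0$. This gives $[\rho]\wedge\bar b=0$ if $[w]\ne0$, and in general by continuity. The line $\rho+\R\bar b$ is transverse to the level curves of $\sw$, so the end is determined. The statement on links is clear.

(b) The quotient equals $\overline{\nabla\sw}\cdot\bar b/(c-a(\tilde w))-1$, where $\overline{\nabla\sw}$ is the mean on $[\rho,\tilde\rho]$. Its derivative in $c$ is close to $1$. By \eqref{bbar}, the Rankine--Hugoniot condition is \eqref{curve} together with $\tilde v=0$. So the quotient vanishes exactly at the Hugoniot speed, and Liu's condition says that it is nonpositive along the edge.
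\end{proof}

\subsection{Fans}

Fix an extended state $(w_l,\rho_l)$ and a value $w_r\neq w_l$. Put $L=|w_r-w_l|$ and $\iota=\mathrm{sign}(w_r-w_l)$. Given a speed $c(\sigma)$ for $0\le\sigma\le L$, set $w=w_l+\iota\sigma$ and solve
\[
\frac{d\rho}{d\sigma}=\frac{\iota\,b}{c-a(w)},\qquad\rho(0)=\rho_l .
\]
This curve is an edge on each interval where $c$ is constant. The function $y=\iota v$ satisfies
\begin{equation}\label{Phi}
\frac{dy}{d\sigma}=\Phi(w,\rho,c):=\frac{\nabla\sw(\rho)\cdot b}{c-a(w)}-1 .
\end{equation}
At $(0,0,-1)$ we have $\Phi=0$ and $\partial_c\Phi=1$. The next proof adapts the fixed point argument of \cite{BB2}.

\begin{lemma}\label{l:fan}
There are $c_0,\eps_0>0$ with the following property. Let $|(w_l,\rho_l)|+L\le\eps_0$, and let $K$ be a finite subset of $(0,L)$ or the whole interval. Assume
\[
|y(0)|\le\eps_0\inf(K\cup\{L\}),\qquad -\eps_0L\le y_r\le0,
\]
with $y_r=0$ if $K=(0,L)$. Then there is a nondecreasing function $c$, unique almost everywhere, such that $|c+1|\le c_0$ and
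\[
y(L)=y_r,\qquad y\le0\text{ on }K,\qquad dc\text{ is concentrated on }K\cap\{y=0\}.
\]
\end{lemma}

\begin{proof}
For a given $c$, let $g(\sigma)=\int_0^\sigma(c-\Phi)$, so that $g+y=y(0)+\int_0^\sigma c$. The conditions say that this function is the greatest convex function which equals $y(0)$ at $0$, equals $g(L)+y_r$ at $L$, and lies below $g$ on $K$. Let $\mathcal Tc$ be the derivative of this convex envelope.

We have $|g'+1|\le C(c_0^2+\eps_0)$. The first slope of the envelope is at least $\inf g'-2\eps_0$, and the last one is at most $\sup g'+\eps_0$. So $\mathcal T$ preserves $\{|c+1|\le c_0\}$ if $\eps_0\ll c_0\ll1$. Moreover, $\mathcal Tc(\sigma)$ is a sup-inf of slopes of chords. Hence
\[
\|\mathcal Tc-\mathcal T\tilde c\|_\infty\le\|g'-\tilde g'\|_\infty\le C(c_0+\eps_0)\|c-\tilde c\|_\infty ,
\]
and $\mathcal T$ is a contraction.
\end{proof}

We call this curve a \emph{fan}. When both ends are true states and $K=(0,L)$, it is the usual composite 1-wave. By Lemma \ref{l:edge}(b), its speed is constant exactly when it is an admissible 1-shock.

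A \emph{$\nu$-state} is a true state with $w\in\nu^{-1}\Z$. A \emph{$\nu$-fan} is a fan between two $\nu$-states for which $K$ corresponds to the intermediate points of $\nu^{-1}\Z$. A \emph{1-front} is a $\nu$-fan with constant speed, and its \emph{sign} is that of $[w]$. Every $\nu$-fan is a chain of 1-fronts of one sign with increasing speeds. The Riemann problem between two $\nu$-states is solved by a $\nu$-fan followed by a contact, either of which may be absent. The total variation of this solution is at most $C|u_r-u_l|$.

\begin{lemma}\label{l:chain}
Consider a chain of consecutive 1-fronts.
\begin{enumerate}
\item[(a)] If the speeds are nondecreasing, the chain becomes a $\nu$-fan, possibly empty, when neighbours of equal speed are joined.
\item[(b)] If the signs are equal and the speeds are nonincreasing, the $\nu$-fan with the same first state and the same last value of $w$ is a single 1-front.
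\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consecutive fronts of equal speed lie on one curve \eqref{curve}. Each lattice value between the two ends of such a group is an end of one of its fronts, or is crossed by one of them in the direction of the total jump. So the group joins into a 1-front, or into nothing. Next, let two adjacent fronts have opposite signs. Apply Lemma \ref{l:edge}(b) from their common state, at the nearest lattice value that both reach. The quotient is nonnegative for the left front and nonpositive for the right one, so the left speed is at least the right speed. Hence, after joining, all signs are equal and the chain is a $\nu$-fan.

(b) Let $c,y$ describe the chain. Let $\bar c,\bar y$ describe the edge from its first state to a true state with its last value of $w$. Put $I=\int|c-\bar c|$ and $d=y-\bar y$. Then
\[
d'=k\,(c-\bar c)+O(I),\qquad \tfrac12\le k\le2,\qquad d(0)=d(L)=0 .
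\]
As $L$ is small, the positive and negative parts of $c-\bar c$ both have integral at least $I/10$. On the initial interval where $c\ge\bar c$, the monotonicity of $c$ gives
\[
d(\sigma)\ge\sigma I\Big(\frac1{20L}-C\Big)\ge0 .
\]
On the remaining interval we integrate from $L$ in the same way. So $\bar y\le y\le0$ at the lattice points.
\end{proof}

\section{Wave front tracking}\label{s:wft}

In this section the flux is $F_\nu$.

\subsection{The algorithm}

The data are step functions whose values are $\nu$-states. At each initial jump and at each collision, we solve the Riemann problem as above. This is Dafermos' algorithm \cite{Da} with exact Rankine--Hugoniot conditions, as in \cite{BCGJ,HJ}. It produces an exact weak solution for the flux $F_\nu$.

\begin{lemma}\label{l:wft}
If $\|u_0\|_{BV^{1/2}}$ is small, independently of $\nu$, the solution exists for all times and $|u|\le C\|u_0\|_{BV^{1/2}}$. The number of interactions is bounded in terms of $\nu$ and the list of initial states only.
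\end{lemma}

\begin{proof}
Let $\sz$ be a Riemann invariant with $r_1\cdot\nabla\sz=0$, such that $(\sw,\sz)$ are coordinates. Then $\nabla\sz(\rho)\cdot b=O(|v|)$, so $\sz$ changes by $O(L^2)$ across a fan. Each interaction replaces a list of values of $w$ by a monotone list with the same ends. Therefore, along a 2-characteristic, $\sum[w]^2\le TV^{1/2}\sw(u_0)$. This bounds $\sz$, as in \cite{BCGJ,HJ}, and keeps all Riemann problems solvable.

Let $N=\nu\,TV\sw(u_0)$. At most $N$ interactions involve 1-fronts of opposite signs. Between two of them, number the jumps of size $1/\nu$ of $w$ from left to right. Say that the gap $j$ is closed when the jumps $j$ and $j+1$ belong to the same front. By Lemma \ref{l:chain}(b), a gap opens only when a contact crosses it. A new contact appears only when some gap closes, and it stays to the right of that gap. So the number $n_j$ of closings of the gap $j$ satisfies
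\[
n_j\le1+n_0+\sum_{1\le i<j}n_i ,
\]
where $n_0$ counts the contacts present at the beginning. This bounds the numbers of closings, of contacts and of crossings, whatever the order of the interactions.
\end{proof}

\subsection{Diagrams}

We now describe the graphs on which the estimates will be made. A \emph{row} is a finite path of nodes and edges, ordered from left to right. A \emph{diagram} is a finite sequence of rows. The first is a single node, and each row is obtained from the previous one by one of four steps.
\begin{itemize}
\item \emph{Split.} A node is inserted in an edge, at a parameter $\mu\in(0,1)$.
\item \emph{Exit.} The last edge and the last node are dropped.
\item \emph{Entry.} The row is replaced by a copy, and each node is joined to its copy by a link. A new edge and a new node are then attached on the left.
\item \emph{Merge.} Given three consecutive nodes $l,m,r$, the part of the row starting at $r$ is replaced by a copy, with links as before. The node $m$ and its two edges are dropped, and a new edge joins $l$ to the copy of $r$.
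\end{itemize}
Edges and links are parametrized by $[0,1]$, and the two parts of a split edge are reparametrized affinely. A copied edge, its copy and the two links between them form a \emph{square}. The first node of the diagram and the nodes attached at entries are the \emph{entry nodes}.

A \emph{function} on the diagram is a continuous function $h$ on the union of all rows and links, which is $C^1$ on each edge and link. We denote by $h^{in}$ the sequence of its values at the entry nodes, and by $h^{out}$ the sequence of its values at the right ends of the rows.

Let $P=(X,Y)$ be a function satisfying \eqref{EL}. A function $W=(W_1,W_2)$ is a \emph{linear solution} if it satisfies \eqref{EL} with $(W_1,W_2)$ in place of $(X,Y)$ and with the same coefficients $\kappa_i(P)$. Constants, $\rho$ and $V$ are linear solutions. The following estimate is proved in Section \ref{s:est}.

\begin{proposition}\label{p:diag}
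Let $1/2\le s<1$. There are $\eps_1,C>0$, independent of the diagram and of $\nu$, with the following property. If $\sup|P|+\|P^{in}\|_s\le\eps_1$, then every linear solution satisfies
\[
\|W^{out}\|_s\le C\|W^{in}\|_s .
\]
\end{proposition}

The next lemma reduces wave interactions to the four steps. Two adjacent fronts are \emph{approaching} if the left one is strictly faster.

\begin{lemma}\label{l:op}
Consider a row of 1-fronts whose first state is small and whose list of values of $w$ is small in $BV^{1/2}$. Each of the following operations can be carried out by finitely many steps, with $P$ small and satisfying \eqref{EL}.
\begin{enumerate}
\item[(O1)] Move the first state along a link, and replace each front by a $\nu$-fan with the same end values of $w$.
\item[(O2)] Replace two approaching fronts by the $\nu$-fan with their outer values of $w$, and each front on their right by a $\nu$-fan with the same end values of $w$.
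\item[(O3)] Join two adjacent fronts of equal speed.
\end{enumerate}
Apart from the removal of constant edges, each merge takes place inside one of the parts being replaced. Entry nodes occur only in (O1), in monotone order along the link.
\end{lemma}

\begin{proof}
By Lemma \ref{l:edge}(a), a row of edges is determined by its first state and by the list of the values $(w,v)$ at its nodes. Erasing an interior term of the list is a merge. If the two edges concerned have the same speed, or if one is constant, the links of this merge are constant. This gives (O3). It also lets us remove a constant edge, by a merge or, for the last edge, by an exit. Moving the first state along a link, with the list unchanged, is an entry with a constant edge followed by its removal.

For (O1) and (O2), we deform the row continuously with a parameter $\tau$. Throughout, each front on the right of the modified part is replaced by a $\nu$-fan with the same end values of $w$. These fans are computed from left to right.

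In (O1), the first state runs along the link. In (O2), let $l,m,r$ be the three nodes. Since the speeds differ, Lemma \ref{l:edge}(a) shows that $w_l\ne w_r$. We replace $m$ by a node $q$ which slides along the left front, from $m$ towards $l$. There are three cases.
\begin{enumerate}
\item[(i)] \emph{The signs are equal.} Join $q$ to $(w_r,0)$ by one edge and slide until $q=l$. By Lemma \ref{l:chain}(b), the result is the $\nu$-fan.
\item[(ii)] \emph{The value $w_l$ lies between $w_m$ and $w_r$.} Join $q$ to $(w_r,0)$ by the fan whose set $K$ corresponds to the lattice values strictly between $w_l$ and $w_r$, and slide until $q=l$. Lemma \ref{l:fan} applies because $|v(q)|\le\eps_0|w_q-w_l|$, by \eqref{Phi}. For $q=m$ this fan is the right front, by uniqueness.
\item[(iii)] \emph{The value $w_r$ lies between $w_l$ and $w_m$.} Join $q$ to $(w_r,0)$ by one edge and slide until $w_q=w_r$. The edge from $l$ to $q$ is now a fan with $y_r\le0$, the set $K$ being given by the lattice. On the next edge $w$ is constant: the line $\rho+\R b$, with $w$ fixed, is an edge. Now keep $w_q=w_r$ and let $v(q)$ tend monotonically to $0$, with $l$ joined to $q$ by the fan of Lemma \ref{l:fan}.
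\end{enumerate}
All these rows stay small, by the first part of the proof of Lemma \ref{l:wft}. Indeed, the pieces adjacent to $q$ change $\sz$ by $O(\sup|w|)$, and every other fan changes it by $O(L^2)$.

By uniqueness, the speeds of the fans on the lattice cells are continuous in $\tau$. They are defined by finitely many polynomial equations and inequalities, by \eqref{curve} and Lemma \ref{l:edge}(a). So they are semi-algebraic functions of $\tau$. Hence there is a finite partition $\tau_0<\dots<\tau_n$ such that the set of lattice points where the speed jumps is constant on each $(\tau_i,\tau_{i+1})$. By continuity, $v=0$ at these points on the closed interval.

Take these points as the interior nodes of the fans. To pass from $\tau_i$ to $\tau_{i+1}$ in (O1), move the first state along the link. In (O2), split an edge adjacent to $q$ at the new value of $(w_q,v(q))$, unless a node is already there, and erase the old node $q$. At each $\tau_i$, the set of nodes is changed by splits and by merges of edges of equal speed.
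\end{proof}

\subsection{Shifts of the fronts}

\begin{proposition}\label{p:shift}
Let $1/2\le s<1$. Let $u^\theta_0$, $0\le\theta\le1$, be step functions with a fixed list of $\nu$-states, small for $\|\cdot\|_s$. Assume that their jump points are affine in $\theta$ and distinct for $0<\theta<1$. Take $U^\theta(0,x)$ independent of $\theta$ near $x=-\infty$, and let $W_0$ be the list of values of the step function $\partial_\theta U^\theta(0,\cdot)$. Then, for all $T\ge0$,
\[
\|u^\theta(T)\|_s\le C\|u_0^\theta\|_s,\qquad \|U^1(T)-U^0(T)\|_s\le C\|W_0\|_s ,
\]
with $C$ independent of $\nu$ and $T$.
\end{proposition}

\begin{proof}
\emph{Dependence on $\theta$.} By Lemma \ref{l:wft}, only finitely many states and speeds occur in the whole family. The positions are computed by finitely many linear operations and comparisons. So, after removing finitely many values of $\theta$, the pattern of fronts is fixed on each remaining interval, and its vertices are affine in $\theta$.

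Let $\theta$ tend to an end $\theta_0$ of such an interval. The limit $u^*$ is piecewise constant. The fronts which, in the limit, leave a given point form a chain with nondecreasing speeds. By Lemma \ref{l:chain}(a), they join into the solution of the Riemann problem at that point. Hence $u^*=u^{\theta_0}$. Thus $U^\theta(T,x)$ is continuous and piecewise affine in $\theta$.

It is therefore enough to bound $u(T)$ and $W(T)=\partial_\theta U^\theta(T)$, for all but finitely many $T$ and, given $T$, for all but finitely many $\theta$. We may assume that no interaction occurs at time $T$.

\emph{The diagram.} The 2-characteristics $\dot x=a(w)$ are transverse to the 1-fronts and foliate the strip $0\le t\le T$. Call one \emph{critical} if it meets an initial jump or an interaction point. Every contact lies on a critical characteristic. After discarding finitely many more values of $\theta$, the critical characteristics also keep their pattern and move affinely near the given $\theta$.

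The 1-fronts crossed by a noncritical characteristic form a row. Let the foot of the characteristic move from $+\infty$ to $-\infty$. When it passes the end of a 1-front at time $T$, the row undergoes an exit.

Now consider the passage through a critical characteristic. Let $(t_0,x_0)$ be its foot, and let $(t_i,x_i)$, $1\le i\le k$, be the later points where it meets 1-fronts. The old row consists of the groups of 1-fronts arriving at these points. The new row consists of the $\nu$-fans leaving them.

If the foot is an initial jump, apply (O1) along its contact, and then let the fronts of its $\nu$-fan enter one by one, with constant links. Next, apply (O2) inside the groups as long as possible. This stops, by the count in Lemma \ref{l:wft}. Finally, apply (O3) inside the groups. By Lemma \ref{l:chain}(a), each group is now a $\nu$-fan. By uniqueness, from left to right, we have reached the new row.

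\emph{The linear solution.} Let a dot denote $d/d\theta$, and put $U_i=U^\theta(t_i,x_i)$. Near $(t_i,x_i)$ the solution is self-similar, so
\[
U=U_i+u\,(x-x_i)-F(u)(t-t_i),\qquad W=\dot U_i-\dot x_i\,u+\dot t_i\,F(u).
\]
On all intermediate edges and links of the $i$-th group, we define
\begin{equation}\label{rigid}
W=\dot U_i-\dot x_i\,\rho+\dot t_i\,V .
\end{equation}
This is a linear solution. Between two consecutive points $w$ is constant, and
\[
x_{i+1}-x_i=a(w)(t_{i+1}-t_i),\qquad U_{i+1}-U_i=-G(w)(t_{i+1}-t_i).
\]
Since $V=a\rho+G$, the formulas \eqref{rigid} for $i$ and $i+1$ agree on all extended states with this value of $w$. So $W$ extends to a linear solution on the whole diagram.

\emph{Conclusion.} The sequences $P^{in}$ and $W^{in}$ are the reversed lists of initial values, with intermediate states of the initial Riemann problems inserted. At each initial jump, $W$ is an affine function of $u$ with scalar slope $-\dot x_0$. By Lemma \ref{l:B},
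\[
\|P^{in}\|_s\le C\|u_0^\theta\|_s,\qquad \|W^{in}\|_s\le C\|W_0\|_s .
\]
The reversed lists of values of $u(T)$ and $W(T)$ are subsequences of $\rho^{out}$ and $W^{out}$. We apply Proposition \ref{p:diag} to $\rho$ and to $W$, and integrate in $\theta$.
\end{proof}

\section{Uniform estimates on a diagram}\label{s:est}

This section proves Proposition \ref{p:diag}. The notation $\lesssim$ hides constants independent of the diagram.

\subsection{The norms}

Let $h_e$ be the restriction of a function $h$ to an edge or link $e$, and put
\[
L_e(h)=\Lip h_e,\qquad O_e(h)=\osc h_e' .
\]
We define
\begin{align*}
N_1(h)&=\max_{\text{rows}}\ \sum_{\text{edges of the row}}L_e(h),\qquad
N_2(h)=\sum_{\text{steps}}\ \max_{\text{links of the step}}L_e(h),\\
M(h)&=\sum_{(e,\tilde e)}\Lip(h_{\tilde e}-h_e)+\sum_{\text{entering and exiting edges}}L_e(h).
\end{align*}
The first sum in $M$ runs over both pairs of opposite sides of every square. For such a pair, $\sup|g_{\tilde e}-g_e|$ is at most $\Lip(g_{\tilde e}-g_e)$ plus the Lipschitz constant of $g$ on an adjacent side. Therefore
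\begin{equation}\label{cross}
\sum_{(e,\tilde e)}\sup|g_{\tilde e}-g_e|\;L_e(h)\le N_1(g)N_2(h)+N_2(g)N_1(h)+M(g)\max_eL_e(h).
\end{equation}

\subsubsection*{Splits}

Let numbers $\phi_e\ge0$ be attached to the edges. Define $\Pi_\phi$ at the nodes as follows. It vanishes at the entry nodes and has the same value at both ends of a link. When an edge $e$ from $l$ to $r$ is split at $\mu$, its value at the new node is
\[
(1-\mu)\Pi_\phi(l)+\mu\,\Pi_\phi(r)+\mu(1-\mu)\phi_e .
\]
We put $\cU[\phi]=\max\Pi_\phi$ and
\[
N_0(h)=\sup|h|+\max_eL_e(h)+\cU[O(h)]+\cU[L(h)^2]^{1/2}.
\]

\begin{lemma}\label{l:max}
For every function $h$,
\begin{align*}
\max_{\text{nodes}}|h|&\le\max|h^{in}|+N_2(h)+\cU[O(h)],\\
\cU\big[\,[h]^2\,\big]&\le2\sup|h|\;\big(\sup|h|+N_2(h)+\cU[O(h)]\big).
\end{align*}
\end{lemma}

\begin{proof}
At the node $n$ created by a split, $h(n)=\bar h+d$, where $\bar h=(1-\mu)h(l)+\mu h(r)$ and $|d|\le\mu(1-\mu)O_e(h)$. Moreover,
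\[
h(n)^2+\mu(1-\mu)[h]^2=(1-\mu)h(l)^2+\mu h(r)^2+d\,(h(n)+\bar h).
\]
Both bounds follow by induction on the steps, applied to $|h|$ and to $h^2+\Pi_{[h]^2}$.
\end{proof}

\subsubsection*{Merges}

A \emph{reference function} is a real function $Z$ which is affine on every edge. At a merge, let $Z'$ and $Z''$ be its increments on the two old edges. We define
\[
\mass Z=\sum_{\text{entering edges}}\big|[Z]\big|+\sum_{\text{copied edges}}\big|[Z]_{\tilde e}-[Z]_e\big|+\sum_{\text{merges}}\big|[Z]_{\text{new}}-Z'-Z''\big| .
\]
This quantity bounds $N_1(Z)$, and also the sum of $|[Z]|$ over the exiting edges. The next lemma is proved in Appendix \ref{a:area}.

\begin{lemma}[Area estimate]\label{l:area}
Any two reference functions satisfy
\[
\sum_{\text{merges}}|Z'\bar Z''-Z''\bar Z'|\lesssim\sup|Z|\,\mass\bar Z+\sup|\bar Z|\,\mass Z .
\]
\end{lemma}

The \emph{loop} of a merge consists of the two old edges, the link at $r$ and the new edge. Let $\pi$ map it onto the boundary of the triangle with vertices $(0,0)$, $(1,0)$, $(1,1)$. These vertices are the images of $l,m,r$. The map is affine on the edges and constant on the link. For $D\ge1$, let $R_D(h)$ be the infimum of
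\[
\sum_j\Big(\sup|Z_j|+\frac{\mass Z_j}D\Big)+\frac1D\sum_{\text{merges }n}\delta_n
\]
over the finite families of reference functions $Z_j$ and the numbers $\delta_n\ge0$ such that, for all $x,y$ on the loop of each merge $n$,
\begin{equation}\label{loop}
|h(x)-h(y)|\le|\pi x-\pi y|_h+\delta_n,\qquad\text{where }\ |\xi|_h=\sum_j|Z_j'\xi_1+Z_j''\xi_2| .
\end{equation}

\subsubsection*{An algebra}

For $A,B\in\{1,2,4,\dots\}$, set
\[
\|h\|_{A,B}=N_0(h)+\frac{N_1(h)}A+\frac{N_2(h)}B+\frac{M(h)}{AB}+R_{AB}(h).
\]
This norm is nonincreasing in $A$ and $B$. A function of norm $1$ should be thought of as oscillating $A$ times across the 1-waves and $B$ times across the 2-waves. Finally, set
\[
\|h\|_{\cX}=\inf\Big\{\sum_{A,B}(AB)^s\|h_{A,B}\|_{A,B}\ :\ h=\sum_{A,B}h_{A,B}\Big\}.
\]
On a fixed diagram this norm is equivalent to the piecewise $C^1$ norm, so it is complete. Since $TVh^{out}\le N_2(h)+M(h)$, we have
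\begin{equation}\label{out}
\|h^{out}\|_s\lesssim\|h\|_\cX .
\end{equation}

\begin{lemma}\label{l:alg}
We have $\|gh\|_{A,B}\lesssim\|g\|_{A,B}\|h\|_{A,B}$ and $\|gh\|_\cX\lesssim\|g\|_\cX\|h\|_\cX$. If $\Psi$ is smooth, the map $h\mapsto\Psi(h)$ is Lipschitz on bounded sets of vector-valued functions in $\cX$, uniformly in the diagram.
\end{lemma}

\begin{proof}
We first check that $h\mapsto\Psi(h)$ preserves bounded sets for $\|\cdot\|_{A,B}$, uniformly in $A$ and $B$. This is clear for $N_1$, $N_2$ and $R_{AB}$. For $N_0$, use $O_e(\Psi(h))\lesssim O_e(h)+L_e(h)^2$. For $M$, use \eqref{cross} and
\[
\Lip\big(\Psi(h_{\tilde e})-\Psi(h_e)\big)\lesssim\Lip(h_{\tilde e}-h_e)+\sup|h_{\tilde e}-h_e|\,L_e(h).
\]
The first product estimate follows by homogeneity. The second follows by using, for each pair of pieces, the larger $A$ and the larger $B$.

Now let $h=\sum h_{A,B}$ be bounded in $\cX$. Let $h^{A,B}$ be the sum of the pieces with indices at most $A$ and $B$, with $h^{A,B}=0$ if an index is $1/2$. Then $\Psi(h)-\Psi(0)$ is the sum over $A,B$ of
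\[
\Psi(h^{A,B})-\Psi(h^{A/2,B})-\Psi(h^{A,B/2})+\Psi(h^{A/2,B/2}).
\]
By Taylor's formula and the first part of the proof, the $(A,B)$ norm of this term is
\[
\lesssim\|h_{A,B}\|_{A,B}+\Big(\sum_{B'}\|h_{A,B'}\|_{A,B'}\Big)\Big(\sum_{A'}\|h_{A',B}\|_{A',B}\Big).
\]
This is summable with the weights $(AB)^s$, so $\Psi(h)$ is bounded in $\cX$. Finally, $\Psi(h)-\Psi(g)=\Psi_1(g,h)(h-g)$ with $\Psi_1$ smooth, which gives the Lipschitz bound.
\end{proof}

\subsection{A two-parameter Young inequality}

Given two functions $g,h$, we define two new functions, both vanishing at the entry nodes:
\begin{itemize}
\item $\cJ_1(g\,dh)$ has differential $g\,dh$ on the edges and is affine on the links;
\item $\cJ_2(g\,dh)$ has differential $g\,dh$ on the links and is affine on the edges.
\end{itemize}
Both are determined step by step. The next proposition is the only place where $s\ge1/2$ is used in this section.

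\begin{proposition}\label{p:young}
If $s\ge1/2$, then $\|\cJ_i(g\,dh)\|_\cX\lesssim\|g\|_\cX\|h\|_\cX$ for $i=1,2$.
\end{proposition}

\begin{proof}
By bilinearity, we may assume $\|h\|_{A,B}<1$ and $\|g\|_{A',B'}<1$, and prove the bound $(ABA'B')^s$. Put $D=\max(A,A')\max(B,B')$.

\emph{Step 1: squares and merges.} By \eqref{cross},
\begin{equation}\label{sq}
\sum_{(e,\tilde e)}\sup|g_{\tilde e}h_{\tilde e}'-g_eh_e'|\lesssim D .
\end{equation}
Let $(Z_j,\delta_n)$ and $(\bar Z_k,\bar\delta_n)$ be the data in \eqref{loop} for $h$ and $g$. At the merge $n$, put
\[
\gamma_n=\delta_n+\bar\delta_n+\sum_{j,k}|Z_j'\bar Z_k''-Z_j''\bar Z_k'| .
\]
Lemma \ref{l:area} gives $\sum_n\gamma_n\lesssim D$. We claim that, for every arc of the loop from $x$ to $y$,
\begin{equation}\label{arc}
\Big|\int_x^yg\,dh\Big|\lesssim|\pi x-\pi y|_h+\gamma_n .
\end{equation}

On the plane, define $\hat h(\xi)=\min_x\big(h(x)+|\xi-\pi x|_h\big)$, and define $\hat g$ in the same way. The function $\hat h$ is 1-Lipschitz for $|\cdot|_h$. So its gradient is a combination of the vectors $(Z_j',Z_j'')$ with coefficients in $[-1,1]$, and likewise for $\hat g$. Hence $|\nabla\hat g\wedge\nabla\hat h|\le\gamma_n$.

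Next, $|\hat h\circ\pi-h|\le\delta_n$ and $|\hat g\circ\pi-g|\le\bar\delta_n$ on the loop. All four functions have size and variation $O(1)$ there. After one integration by parts, we see that replacing $g,h$ by $\hat g\circ\pi,\hat h\circ\pi$ changes the integral by $O(\gamma_n)$. By Stokes' formula, the image of the arc can then be replaced by the segment $[\pi x,\pi y]$, with a further error $O(\gamma_n)$. On this segment the integral is $O(|\pi x-\pi y|_h)$. This proves \eqref{arc}.

\emph{Step 2: direct bounds.} We show that
\begin{equation}\label{direct}
\|\cJ_1(g\,dh)\|_{1,D/A}\lesssim A,\qquad \|\cJ_2(g\,dh)\|_{D/B,1}\lesssim B .
\end{equation}

Let $f=\cJ_1(g\,dh)$. Every row starts at an entry node, so $\sup|f|\le N_1(f)\le A$. On the edges,
\[
L_e(f)\le L_e(h),\qquad O_e(f)\le O_e(h)+L_e(g)L_e(h).
\]
Thus $N_0(f)\lesssim A$. Since $f$ is affine on the links, the two pairs of sides of a square are both controlled by \eqref{sq}, and $M(f)\lesssim D$.

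Consider the increment of $f$ on the first link of a step. At an entry it is at most $L_e(h)$, where $e$ is the entering edge. At a merge it is $O(\gamma_n)$, by \eqref{arc}. From one link to the next, it changes by at most a term of \eqref{sq}. So $N_2(f)\lesssim D$.

Finally, by \eqref{arc}, $f$ satisfies \eqref{loop} with the data $(CZ_j,C\gamma_n)$. Hence $R_{D/A}(f)\lesssim A$, and the first bound is proved.

Now let $f=\cJ_2(g\,dh)$, which is a reference function. We have $N_2(f)\le B$, and Lemma \ref{l:max} gives $N_0(f)\lesssim B$. The squares contribute $O(D)$ to $\mass f$, by \eqref{sq}. An entry or a merge contributes the increment of $f$ on its first link, and these add up to at most $B$. So
\begin{equation}\label{massf}
\mass f+N_1(f)+M(f)\lesssim D .
\end{equation}
The function $f$ satisfies \eqref{loop} with the single reference function $f$ and with $\sum\delta_n\le2N_2(f)$. Hence $R_{D/B}(f)\lesssim B$, and the second bound is proved.

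\emph{Step 3: exact differentials.} Let $k=gh$, whose norm with the indices $\max(A,A')$ and $\max(B,B')$ is $O(1)$. Put $Q_i=k-\cJ_i(dk)$. We show that
\begin{equation}\label{exact}
\|Q_1\|_{1,D}\lesssim1,\qquad\|Q_2\|_{D,1}\lesssim1 .
\end{equation}

On each row, $Q_1$ is constant and equals the value of $k$ at the left end. On a link, $Q_1'=k'-[k]+\Delta$, where $\Delta$ is the change of this constant during the step. We have $\Delta=0$ at a merge, and $\sum|\Delta|\le N_2(k)+M(k)$. It follows that
\[
N_0(Q_1)\lesssim1,\qquad N_1(Q_1)=0,\qquad N_2(Q_1)+M(Q_1)\lesssim D .
\]
Also, \eqref{loop} holds without reference functions, with $\sum\delta_n\le2N_2(k)$. This gives the first bound.

The function $Q_2$ is constant on the links, equals $k$ at the entry nodes, and has $O_e(Q_2)=O_e(k)$ on the edges. Since $L_e(Q_2)\le|[Q_2]|+O_e(k)$, Lemma \ref{l:max} gives $N_0(Q_2)\lesssim1$. In particular, the reference function $\cJ_2(dk)=k-Q_2$ has size $O(1)$. By \eqref{massf}, applied to the pair $(1,k)$, its mass is $O(D)$. Therefore $N_1(Q_2)+M(Q_2)\lesssim D$ and $R_D(Q_2)\lesssim1$. This gives the second bound.

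\emph{Step 4: conclusion.} If $A\le A'$, then \eqref{direct} and $1-s\le s$ give
\[
\|\cJ_1(g\,dh)\|_\cX\lesssim A^{1-s}D^s\le A^s(A'BB')^s .
\]
If $A>A'$, we integrate by parts:
\[
\cJ_1(g\,dh)=k-Q_1-\cJ_1(h\,dg).
\]
The first two terms have norm $O(D^s)$, by \eqref{exact}. The last one falls under the previous case. For $\cJ_2$ we argue in the same way, comparing $B$ with $B'$.
\end{proof}

\subsection{Proof of Proposition \ref{p:diag}}

A sequence $d$ of values at the entry nodes has two natural extensions. The function $E_1d$ is constant on the links and affine on the edges. The function $E_2d$ is constant on the edges and affine on the links. We have $\mass E_1d=N_2(E_2d)=TVd$. With Lemma \ref{l:max}, this gives
\[
\|E_1d\|_{A,1}+\|E_2d\|_{1,A}\lesssim\sup|d|+A^{-1}TVd .
\]
Hence $\|E_id\|_\cX\lesssim\|d\|_s$. A function $W$ is a linear solution if and only if
\begin{equation}\label{duh}
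W_1=E_1W_1^{in}+\cJ_2\big(\kappa_2(P)\,dW_2\big),\qquad W_2=E_2W_2^{in}+\cJ_1\big(\kappa_1(P)\,dW_1\big).
\end{equation}
The function $P=(X,Y)$ itself solves \eqref{duh}.

Since $\kappa_i(0)=0$, Lemma \ref{l:alg} and Proposition \ref{p:young} allow us to solve this nonlinear equation by contraction. We obtain a solution $\tilde P$ with the same entry values as $P$ and with $\|\tilde P\|_\cX\lesssim\eps_1$.

We claim that $\tilde P=P$. Each new node of an entry or a merge, other than an entry node, is the common end of an edge and a link. Going from left to right, the origins of this edge and this link are already known. The unknowns are $[X]$ on the edge and $[Y]$ on the link. By \eqref{EL}, the other two increments are functions of these unknowns with Lipschitz constant $O(\eps_1)$. So there is at most one small solution, and the claim follows by induction.

Thus $\|\kappa_i(P)\|_\cX\lesssim\eps_1$, and \eqref{duh} gives
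\[
\|W\|_\cX\le C\|W^{in}\|_s+C\eps_1\|W\|_\cX .
\]
We absorb the last term and use \eqref{out}. \qed

\section{Well-posedness for $s>1/2$}\label{s:wp}

We now prove Theorem \ref{t:main}. All data below are small in $B^s$, hence also in $B^{1/2}$.

\subsection{Passage to the limit}

Let $u_0,\bar u_0$ be compactly supported step functions with values among the $\nu$-states, and let the potentials vanish at $-\infty$. Join the two data by the functions $\bar u_0\mathbf 1_{x<\theta}+u_0\mathbf 1_{x\ge\theta}$, which are also small. On each interval of a common partition, Proposition \ref{p:shift} applies, and $W_0$ has a single jump. Summing, we get for the front tracking solutions
\begin{equation}\label{L1}
\|\bar U(t)-U(t)\|_s\le C\|\bar u_0-u_0\|_{L^1}.
\end{equation}

Every compactly supported $u_0$ is the $L^1$ limit of such step functions $u_{0,\nu}$, with $\limsup\|u_{0,\nu}\|_s\le\|u_0\|_s$. To see this, sample $u_0$ on a grid and then round the values. The potentials $U_\nu$ are uniformly Lipschitz. By Ascoli's theorem, they converge locally uniformly along one subsequence for a countable $L^1$-dense set of data. By \eqref{L1}, they then converge for all data, and the limit does not depend on the choice of $u_{0,\nu}$.

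By Proposition \ref{p:shift} and Lemma \ref{l:B}(b), $u_\nu(t)$ converges in $L^1_{loc}$ for each $t$. The limit $S_tu_0$ satisfies $\|S_tu_0\|_s\le C\|u_0\|_s$ and \eqref{L1}. It is a weak solution, because $F_\nu\to F$; its continuity in time follows from that of $U$ and from compactness.

The semigroup property, the finite speed of propagation, and the invariance under translations and dilations all pass to the limit. By truncation, $S$ extends to small data without compact support. By \eqref{L1}, it is continuous for $L^1_{loc}$ convergence on the small ball of $B^s$. We write $\mathsf S_t$ for the induced evolution of the potentials.

For Riemann data, $S$ gives the fan with $K=(0,L)$ followed by a contact. Indeed, the speeds of the $\nu$-fans are monotone, so they converge along a subsequence, and the conditions of Lemma \ref{l:fan} pass to the limit. Consequently,
\begin{equation}\label{adm}
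\text{$S$ propagates a jump as a single discontinuity if and only if it is admissible.}
\end{equation}

\subsection{Stability}

To prove \eqref{lip}, first let $u_0,\bar u_0$ be compactly supported step functions on a common partition. Adding a constant, we may assume that their potentials agree at $-\infty$.

Let $u_0^\theta$ equal $\bar u_0$ on the left fraction $\theta$ of each interval of the partition, and $u_0$ on the rest. By cutting the segment $[u_0,\bar u_0]$ into many equal parts, we may assume that the two data are so close that $u_0^\theta$ is small in $B^s$. For this family, $W_0$ is the list of values of $\bar U(0)-U(0)$ at the points of the partition. We apply Proposition \ref{p:shift} to the rounded data and let $\nu\to\infty$. This gives \eqref{lip} for step functions.

Compactly supported data are reached by \eqref{L1}. General data are reached by truncation, which acts on the potentials as a monotone change of variable. The same proof gives \eqref{lip} with the norm $\|\cdot\|_{1/2}$. Finally, \eqref{holder} follows from \eqref{lip} and Lemma \ref{l:B}(a),(e).

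\subsection{Admissibility and uniqueness}

The next lemma replaces the structure theorem for $BV$ functions. The idea of using continuity in time at almost every time is borrowed from Bressan and De Lellis \cite{BDL}.

\begin{lemma}\label{l:blow}
Let $u$ be a weak solution with $\sup_t\|u(t)\|_s<\infty$. For almost every $t$ the following holds. For all sequences $h_n\downarrow0$ and $x_n\in\R$, a subsequence of
\[
u_n(\tau,\xi)=u(t+h_n\tau,\ x_n+h_n\xi)
\]
converges in $L^1_{loc}(\R)$ for every $\tau\ge0$. The limit is either a constant, or one of the jumps of $u(t,\cdot)$ travelling with its Rankine--Hugoniot speed.
\end{lemma}

\begin{proof}
Let $\mathcal G(t)$ be the closure of the graph of $u(t,\cdot)$ in $[-\infty,\infty]\times\R^2$. By continuity in $L^1_{loc}$, the set of times at which $\mathcal G(t)$ meets a given open set is open. So $\mathcal G$ is a Borel map into the separable space of compact sets with the Hausdorff distance. By Lusin's theorem, it is approximately continuous at almost every $t$. Fix such a time.

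Along a subsequence, $x_n\to x\in[-\infty,\infty]$ and the rescaled potentials converge. By Lemma \ref{l:B}(b), $u_n(\tau)$ converges for each $\tau$, and the limit $u_\infty$ is a weak solution. Since $\mathcal G(t+h_n\tau)\to\mathcal G(t)$ in measure with respect to $\tau$, this limit takes only the values $u_\pm=u(t,x\pm)$. There is only one value if $x$ is infinite.

If $u_-\ne u_+$, write $u_\infty=u_-+\chi\,[u]$ with $\chi\in\{0,1\}$. Then
\[
[u]\,\partial_\tau\chi+[F]\,\partial_\xi\chi=0 .
\]
So either $\chi$ is constant, or $[F]=c[u]$ and $\chi$ is transported with speed $c$. Finally, $u_\infty(0,\cdot)$ is a constant or a single step from $u_-$ to $u_+$, because $u(t,\cdot)$ has one-sided limits.
\end{proof}

Apply the lemma to $u(t)=S_tu_0$, with $x_n$ equal to a jump point of $u(t,\cdot)$. The limit is the travelling jump. By the invariance and the continuity of $S$, it is also a trajectory of $S$. By \eqref{adm}, the jump is admissible. So $S_tu_0$ is an entropy solution.

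For uniqueness we adapt the error formula of \cite{Br}. Let $s>1/2$, and let $u$ be an entropy solution which stays small in $B^s$. Put
\[
E_h=U(t+h)-\mathsf S_hU(t)=\int_0^h\big(F(S_\tau u(t))-F(u(t+\tau))\big)\,d\tau .
\]
The integral formula shows that $\|E_h\|_{BV^s}\le Ch$ for all $t$ and $h$.

We claim that $\sup|E_h|=o(h)$ for almost every $t$. Take a time at which Lemma \ref{l:blow} holds and all jumps are admissible, and take any $h_n\downarrow0$ and $x_n$. By \eqref{adm}, the limit $u_\infty$ is a trajectory of $S$. So, along a subsequence, the rescalings of $U(t+\cdot)$ and of $\mathsf S_{\cdot}U(t)$ converge to the same potential. Hence $E_{h_n}(x_n)/h_n\to0$ along this subsequence, which proves the claim.

Since $s>1/2$, Lemma \ref{l:B}(a) gives
\[
\|E_h\|_{1/2}\le C(\sup|E_h|)^{1-\frac1{2s}}\,\|E_h\|_{BV^s}^{\frac1{2s}} .
\]
The right-hand side is $O(h)$ for all $t$, and $o(h)$ for almost every $t$.

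Fix $T$ and $x$, and put $\Theta(t)=(\mathsf S_{T-t}U(t))(x)$. By \eqref{lip} with the norm $\|\cdot\|_{1/2}$,
\[
|\Theta(t+h)-\Theta(t)|\le C\|E_h\|_{1/2}.
\]
So $\Theta$ is Lipschitz, and its derivative vanishes almost everywhere. Hence $U(T)=\mathsf S_TU(0)$, and the proof of Theorem \ref{t:main} is complete. \qed

\section{Two entropy solutions with the same data $u_0\in BV^{1/2-0}$}\label{s:non}

This section proves Theorem \ref{t:non}. The position of the shock will solve a differential equation driven by two oscillating signals. The resonance we use is of the kind found by Davie \cite{Dav} for equations driven by rough paths. An equation driven by two waves also underlies the ill-posed $3\times3$ example with $L^\infty$ data in \cite{BS}.

Write $f=-w+w^6/6$ and $q=-w^2/2+w^7/7$ for the two fluxes. For Lipschitz solutions, \eqref{ex} is equivalent to
\begin{equation}\label{diagex}
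\partial_tw+(-1+w^5)\,\partial_xw=0,\qquad\partial_tz=0 .
\end{equation}

\subsubsection*{The shock}

Fix a small $\eps>0$. Consider the 1-shock from a state $(w,z)$ near $0$ to a state $(-\eps,z_r)$. Let $c$ be its speed and $R=1+1/c$. The Rankine--Hugoniot conditions read
\[
R\,[f]=[w^6/6]+[z^2/2],\qquad R\,[q]=[w^7/7]+[z].
\]
At $w=z=0$ we have $[f]\approx\eps$, $[q]\approx-\eps^2/2$ and $R\approx\eps^5/6>0$. Put $J=[f]-z_r[q]$, which is positive. Then $R$ and $z_r$ are smooth functions of $(w,z)$ near $0$. Differentiating the two conditions gives
\[
\partial_w\log R(0,z)=-\frac1J,\qquad \partial_zz_r(0,0)=\frac{[f]}J .
\]
Therefore
\begin{equation}\label{gamma}
\gamma:=\partial_z\partial_w\log R(0,0)=-\frac{[q]\,[f]}{J^3}>0 .
\end{equation}

These shocks are admissible. Indeed, on the corresponding edge, \eqref{Phi} gives $y'=(\lambda_1(w)-c)/c$ at each zero of $y$. This expression increases strictly along the edge. On a component of $\{y>0\}$ we would have $y'\ge0$ at the left end and $y'\le0$ at the right end, which is impossible.

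They also dissipate $\eta$, whose flux is $2q$. On the edge, $dV=c\,d\rho$ and $V-F(\rho)=-v\tilde b$, where $\tilde b$ is close to $b$. An integration by parts gives
\[
c[\eta]-[2q]=\int\nabla\eta(\rho)\cdot d\big(V-F(\rho)\big)=\int_0^L\frac yc\,D^2\eta(\tilde b,b)\,d\sigma\ge0 .
\]

\subsubsection*{The data}

From now on, constants may depend on $\eps$. Let $k=\sqrt{8/\gamma}$. Let $\chi$ be a smooth cut-off, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, and let $r>0$ be small. For $\alpha,\beta>0$, put
\[
\omega(\alpha)=k\sqrt\alpha\,\sin(1/\alpha)\,\chi(\alpha/r),\qquad
\zeta(\beta)=-k\sqrt\beta\,\cos(1/\beta)\,\chi(\beta/r).
\]
Define the increasing bi-Lipschitz maps
\[
\varphi(\alpha)=\int_0^\alpha R(\omega,0),\qquad\psi(\beta)=\int_0^\beta\frac{R(0,0)}{R(0,\zeta)} .
\]
For $x<0$, the data are given by
\[
w_0(-\varphi(\alpha))=\omega(\alpha),\qquad z_0(-\psi(\beta))=\zeta(\beta).
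\]
For $x\ge0$, they equal $(-\eps,z_r(0,0))$.

Between the $n$-th and $(n+1)$-th zeros of the trigonometric factor, $\omega$ and $\zeta$ have variation $O(n^{-1/2})$. So, for every $s<1/2$,
\[
TV^s\omega+TV^s\zeta\le C\sum_{n\ge1/(4r)}n^{-1/(2s)} .
\]
The right-hand side is finite and tends to $0$ with $r$.

On $x\le0$, the function $w_0^5$ has Lipschitz constant $O(\sqrt r)$. So the first equation in \eqref{diagex} has a continuous solution
\[
w(t,x)=w_0(x+t-tw^5)\qquad\text{in }\{x+t\le0,\ 0\le t\le1\}.
\]
It is smooth for $x+t<0$. It vanishes for $x+t\le-\varphi(r)$, and in that region we extend it by $0$ to all times.

\subsubsection*{The equation of the shock}

We look for a shock whose left state is $(w(t,x),z_0(x))$. Use the coordinates
\[
x=-\psi(\beta),\qquad x+t=-\varphi(\alpha)
\]
in the sector $\beta/2\le\alpha\le2\beta$, where $t$ is comparable to $\beta$. The condition $d(x+t)/dx=R$ becomes
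\begin{equation}\label{ode}
\frac{d\alpha}{d\beta}=H(\alpha,\beta):=\frac{R\big(w(t,x),\zeta(\beta)\big)\,R(0,0)}{R\big(\omega(\alpha),0\big)\,R\big(0,\zeta(\beta)\big)} .
\end{equation}
For small $r$, the function $H$ is continuous on the closed sector and $|H-1|<1/2$. So forward solutions exist globally and stay in the sector.

As $\beta\to0$, we have $|w_0'|=O(\beta^{-3/2})$ near $x+t$, and $tw^5=O(\beta^{7/2})$. Thus $w(t,x)=\omega(\alpha)+O(\beta^2)$. With \eqref{gamma}, this gives
\[
H=1+\gamma\,\omega(\alpha)\,\zeta(\beta)+o(\beta).
\]
Introduce the phase difference $\phi=1/\beta-1/\alpha$. Then \eqref{ode} reads
\[
\beta\phi'=\frac{H-1}\beta-2\phi H+\beta\phi^2H .
\]
Since $\gamma k^2=8$, we obtain, uniformly for bounded $\phi$,
\begin{equation}\label{phase}
\beta\phi'=4\sin\phi-2\phi-4\sin(2/\beta-\phi)+o(1).
\end{equation}

Now consider the two curves
\[
\phi_\pm(\beta)=\pm\Big(\frac\pi2-2\beta\sin\frac2\beta\Big).
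\]
On them, the right-hand side of \eqref{phase} equals $\pm(4-\pi+4\cos(2/\beta))+o(1)$, whereas $\beta\phi_\pm'=\pm4\cos(2/\beta)+o(1)$. As $4>\pi$, there is $\beta_*>0$ such that the regions $\{\phi\ge\phi_+\}$ and $\{\phi\le\phi_-\}$ are disjoint and forward invariant on $(0,\beta_*]$.

For large $n$, start a solution of \eqref{ode} at the point
\[
\alpha_n=\frac1{n\pi},\qquad\beta_n^\pm=\frac1{n\pi\pm\pi/2},
\]
which lies on the curve $\phi_\pm$. By Ascoli's theorem, subsequences converge to two solutions $\alpha^\pm$ of \eqref{ode} with $\alpha^\pm(0)=0$. They lie in the two invariant regions, so they are distinct.

\subsubsection*{The two solutions}

Each of $\alpha^\pm$ defines a $C^1$ curve issued from the origin, with speed close to $-1$. On its left we take $(w(t,x),z_0(x))$. On its right we take $w=-\eps$ and a function $z$ independent of time. This function equals $z_0$ for $x\ge0$, and for $x<0$ it equals the value $z_r$ left by the shock when it passed through $x$. This defines two distinct entropy solutions $u^\pm$, continuous outside the shock.

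The shock is transverse to both families of characteristics on its left. So the left traces of $w$ and $z$ are monotone reparametrizations of $\omega$ and $\zeta$. Given $s<1/2$, we conclude that $\|u^\pm(t)\|_{BV^s}\le C_0\eps$ for small $r$, where $C_0$ is an absolute constant. It remains to rename $\eps$.

For the last assertion, replace $w_0$ by $0$ for $x>-\varphi(\alpha_n)$, and $z_0$ by $0$ for $x>-\psi(\beta_n^\pm)$, on the left of the jump. Place the jump so that a straight shock with speed $c(0,0)$ reaches the point $(\alpha_n,\beta_n^\pm)$. From there, continue with the solution of \eqref{ode} chosen above. These entropy solutions have $BV$ data, are Lipschitz on each side of the shock, and converge to $u^\pm$. This proves Theorem \ref{t:non}. \qed

\begin{remark}
The proof is unchanged if $\sqrt\alpha$ and $\sqrt\beta$ are replaced by $\alpha^\vartheta$ and $\beta^{1-\vartheta}$, with $1/2\le\vartheta<1$. Then $w_0\in BV^{\vartheta-0}$ and $z_0\in BV^{1-\vartheta-0}$. So, in the spaces $BV^s\times L^\infty$ used for the existence theorems of \cite{BCGJ,HJ}, uniqueness fails for \eqref{ex} for every $s<1$.
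\end{remark}

\appendix

\section{On the spaces $B^s$}\label{a:B}

We prove Lemma \ref{l:B}.

(a) The first inequality follows from $(TV^sf_j)^s\le(2\sup|f_j|)^{1-s}(TVf_j)^s$, and the second from the decomposition with one term. For the third, assume $\|f\|_{BV^{s'}}=1$, and let $m(x)\in[0,1]$ be the $TV^{s'}$ variation of $f$ up to $x$. On each set $\{i2^{-j}\le m<(i+1)2^{-j}\}$, let $g_j$ be one of the values taken there by $f$. Then
\[
|f-g_j|\le2^{-js'},\qquad TVg_j\le2^{j(1-s')},
\]
the second bound by H\"older's inequality. Choose $j_0$ with $2^{-j_0s'}$ comparable to $\sup|f|$, and use the decomposition $f=g_{j_0}+\sum_{j>j_0}(g_j-g_{j-1})$.

(b) A monotone change of variable acts on each piece. For the other statements, apply Helly's theorem to each piece, and then Fatou's lemma. The tails of the series are uniformly $O(2^{-js})$.

(c) With $f^j=f_0+\dots+f_j$, use the pieces $\Psi(f^j)-\Psi(f^{j-1})$. Their size is at most $\Lip(\Psi)\sup|f_j|$, and their variation is at most $2\Lip(\Psi)\sum_{i\le j}TVf_i$. The weighted sum converges because $s<1$.

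(d) The inserted terms can be written as $f_i+L_{i,k}(f_{i+1}-f_i)$, with matrices $L_{i,k}$ of rank at most one, bounded and of bounded variation in $k$. With these matrices fixed, insertion is a linear map which is bounded for $\sup|\cdot|$ and for $TV$.

(e) We may take $f$ scalar. Up to a countable set, $\{f'>0\}$ is a union of maximal intervals $I$, and
\[
\int_I|f'|^{1+1/s}\le2\sup|f|\,\sup_I|f'|^{1/s}.
\]
Two such intervals are separated by a point where $f'\le0$. So $\sum_I\sup_I|f'|^{1/s}\le\|f'\|_{BV^s}^{1/s}$. The set $\{f'<0\}$ is treated in the same way.

\section{The area swept by cutting corners}\label{a:area}

We prove Lemma \ref{l:area}. The method is a localized version of the area functional of Bianchini and Bressan \cite{BB1}. Their bound is quadratic in the length of the curve, and we need one that is linear.

By homogeneity, assume $\sup|Z|=\sup|\bar Z|=1$. On each row, $(Z,\bar Z)$ describes a plane polygonal line of diameter less than $3$. Let $e(x)$ be its unit tangent, as a function of arc length. With $\Lambda=200$, put
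\[
\mathcal Q=\iint_{x<y}|e(x)-e(y)|\,\exp\Big(-\frac{y-x}\Lambda\Big)\,dx\,dy,\qquad
\mathcal L=\mathcal Q+(6+8\Lambda)\,\text{length}.
\]
A change of $e$ changes $\mathcal Q$ by at most $2\Lambda$ times its $L^1$ norm. Inserting or removing a segment of length $\ell$ changes $\mathcal Q$ by at most $6\Lambda\ell$. Hence adding a vector $\xi$ to one side of the line changes $\mathcal L$ by $O(|\xi|)$.

A split leaves $\mathcal L$ unchanged, and an exit does not increase it. A merge consists in cutting a corner and then changing some sides. The changes of sides at all entries and merges increase $\mathcal L$ by $O(\mass Z+\mass\bar Z)$ in total. So it suffices to show that cutting a corner with sides $\ell_1e_1$ and $\ell_2e_2$ decreases $\mathcal L$ by at least $g/5$, where
\[
g=\ell_1\ell_2|e_1-e_2|\ge|Z'\bar Z''-Z''\bar Z'| .
\]

Let $I=I_1\cup I_2$ be the corresponding interval, of length $\ell=\ell_1+\ell_2\le6$. Let $\ell-\delta$ be the length of the chord. Then
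\[
\ell_1\ell_2|e_1-e_2|^2=\ell^2-(\ell-\delta)^2\le12\delta .
\]
First replace $e$ on $I$ by its mean $\bar e$. The contribution of the pairs inside $I$ decreases by at least $\exp(-6/\Lambda)\,g\ge0.97\,g$.

Now let $y$ lie outside $I$, at distance $d(y)$. Put $k_i=|e_i-e(y)|$, and let $m_i$ be the mean of the exponential weight over $x\in I_i$. By convexity, the contribution of $y$ increases by at most
\[
\frac{\ell_1\ell_2}\ell\,|m_1-m_2|\,|k_1-k_2|\le\frac{\ell_1\ell_2}{2\Lambda}\exp\Big(-\frac{d(y)}\Lambda\Big)|k_1-k_2| .
\]
Let $2\alpha$ be the angle between $e_1$ and $e(y)$, so that $k_1=2|\sin\alpha|$. The addition formula for the sine gives
\[
|k_1-k_2|\le|e_1-e_2|\,|\cos\alpha|+\tfrac12|e_1-e_2|^2 ,
\]
and
\[
|\cos\alpha|\le\frac{1+\cos^2\alpha}2=\frac34+\frac14\,e_1\cdot e(y).
\]
On each side of $I$, the integral of $\exp(-d/\Lambda)$ is at most $\Lambda$. The integral of $\exp(-d/\Lambda)\,e_1\cdot e$ is at most $3$, by the second mean value theorem and the bound on the diameter. So the total increase is at most
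\[
\Big(\frac34+\frac3{4\Lambda}\Big)g+6\delta .
\]

It remains to replace $\bar e$ by a unit vector and to remove a length $\delta$. This increases $\mathcal Q$ by at most $8\Lambda\delta$, while the length decreases by $\delta$. Altogether, $\mathcal L$ decreases by at least $g/5$. \qed

\begin{thebibliography}{99}

\bibitem{AM} F. Ancona, A. Marson, Well-posedness for general $2\times2$ systems of conservation laws, Mem. Amer. Math. Soc. 169 (2004).

\bibitem{BP} J. Bergh, J. Peetre, On the spaces $V_p$ $(0<p\le\infty)$, Boll. Un. Mat. Ital. 10 (1974).

\bibitem{Bi} S. Bianchini, Stability of $L^\infty$ solutions for hyperbolic systems with coinciding shocks and rarefactions, SIAM J. Math. Anal. 33 (2001).

\bibitem{BB1} S. Bianchini, A. Bressan, On a Lyapunov functional relating shortening curves and viscous conservation laws, Nonlinear Anal. 51 (2002).

\bibitem{BB2} S. Bianchini, A. Bressan, Vanishing viscosity solutions of nonlinear hyperbolic systems, Ann. of Math. 161 (2005).

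\bibitem{BCGJ} C. Bourdarias, A. P. Choudhury, B. Guelmame, S. Junca, Entropy solutions in $BV^s$ for a class of triangular systems involving a transport equation, arXiv:2402.16820.

\bibitem{Br} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.

\bibitem{BC} A. Bressan, R. M. Colombo, The semigroup generated by $2\times2$ conservation laws, Arch. Ration. Mech. Anal. 133 (1995).

\bibitem{BDL} A. Bressan, C. De Lellis, A remark on the uniqueness of solutions to hyperbolic conservation laws, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{BG} A. Bressan, P. Goatin, Stability of $L^\infty$ solutions of Temple class systems, Differential Integral Equations 13 (2000).

\bibitem{BMV} A. Bressan, E. Marconi, G. Vaidya, Uniqueness domains for $L^\infty$ solutions of $2\times2$ hyperbolic conservation laws, Arch. Ration. Mech. Anal. 249 (2025).

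\bibitem{BS} A. Bressan, W. Shen, Uniqueness for discontinuous ODE and conservation laws, Nonlinear Anal. 34 (1998), 637--652.

\bibitem{CVY} R. M. Chen, A. F. Vasseur, C. Yu, Non-uniqueness for continuous solutions to 1D hyperbolic systems, arXiv:2407.02927.

\bibitem{CFK} J. Cheng, C. Faile, S. G. Krupa, The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration, arXiv:2601.01349.

\bibitem{Da} C. M. Dafermos, Polygonal approximations of solutions of the initial value problem for a conservation law, J. Math. Anal. Appl. 38 (1972).

\bibitem{Dav} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, Appl. Math. Res. Express (2008).

\bibitem{Gl} O. Glass, $2\times2$ hyperbolic systems of conservation laws in classes of functions of bounded $p$-variation, arXiv:2405.02123.

\bibitem{HJ} B. Haspot, S. Junca, Fractional $BV$ solutions for $2\times2$ systems of conservation laws with a linearly degenerate field, arXiv:2004.02471.

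\bibitem{Kr} S. G. Krupa, The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture, arXiv:2609.09353.

\bibitem{Liu} T.-P. Liu, The entropy condition and the admissibility of shocks, J. Math. Anal. Appl. 53 (1976).

\bibitem{Y} L. C. Young, An inequality of the H\"older type, connected with Stieltjes integration, Acta Math. 67 (1936).

\end{thebibliography}
\end{document}
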